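\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ms}{\operatorname{SS}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\step}[1]{\vskip .1in \noindent {\em #1}}

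\begin{document}

\title[Reeb chords and nonpositive curvature]{Reeb chords in cosphere bundles of nonpositively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Arnol'd's chord conjecture for every Legendrian torus in the cosphere bundle of every closed manifold of nonpositive curvature, and for every contact form. In negative curvature we prove it for every Legendrian whose fundamental group maps into a convex cocompact subgroup of infinite index. For hyperbolic three-manifolds, infinite index alone is enough. The proof attaches two sheaves to a Legendrian without chords and computes their pairing on a hyperplane that separates two lifts of the Legendrian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Legendrian contact homology is built from Reeb chords. Blakey-Chanda-Sun-Woodward \cite{bcsw} construct it for Legendrians, chiefly tori, in circle-fibered contact manifolds, where a periodic Reeb flow supplies the chords. Their aim is to extend the theory of augmentation varieties, developed for Legendrian tori in cosphere bundles in work such as Aganagic-Ekholm-Ng-Vafa \cite{aenv}. The most basic question about such a theory is whether, for an arbitrary contact form, there is any chord at all. This is the chord conjecture of Arnol'd \cite{arnold}. Shelukhin \cite{shelukhin} recently proved it for relatively spin Legendrians in circle-fibered contact manifolds. This paper treats cosphere bundles of nonpositively curved manifolds. We have in mind especially hyperbolic manifolds, whose geodesic flows are as far from periodic as possible.

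Let $Q$ be a closed connected manifold and $S^*Q$ its cosphere bundle with the standard contact structure. For a closed connected Legendrian $\Lambda \subset S^*Q$, denote by $P_\Lambda \subset \pi_1(Q)$ the image of $\pi_1(\Lambda)$. A {\em chord} is a Reeb trajectory of positive length with both ends on $\Lambda$. Our first result is the following:

\begin{theorem} \label{tori}
Suppose that $Q$ admits a metric of nonpositive sectional curvature and that $P_\Lambda$ is amenable and of infinite index. Then $\Lambda$ has a chord for every contact form. In particular, every Legendrian torus in $S^*Q$ has a chord for every contact form.
\end{theorem}

In rank one, much larger groups are allowed. A nonpositively curved manifold of dimension at least two has {\em rank one} if its universal cover contains a geodesic that bounds no flat half-plane. Every negatively curved manifold has rank one. A subgroup of the fundamental group is {\em convex cocompact} if it acts cocompactly on a non-empty closed convex subset of the universal cover. In negative curvature this is the same as being quasiconvex.

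\begin{theorem} \label{rankone}
Suppose that $Q$ is nonpositively curved of rank one and that $P_\Lambda$ is contained in a convex cocompact subgroup of infinite index. Then $\Lambda$ has a chord for every contact form.
\end{theorem}

\begin{corollary} \label{hyp}
The Legendrian $\Lambda$ has a chord for every contact form in each of the following cases.
\begin{enumerate}
\item $Q$ is a hyperbolic three-manifold and $P_\Lambda$ has infinite index. This holds whenever $b_1(\Lambda) < b_1(Q)$.
\item $\pi_1(\Lambda)$ has $m$ generators, and $Q$ has dimension at least two, curvature at most $-1$ and injectivity radius at least a constant $r(m)$ depending only on $m$.
\end{enumerate}
\end{corollary}

No orientability, spin, Maslov class or non-degeneracy condition is imposed. The results do not settle the conjecture for all Legendrians in negative curvature. In particular, the method gives nothing when $P_\Lambda$ has finite index.

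The conjecture was proved by Mohnke \cite{mohnke} for subcritically fillable contact manifolds and by Hutchings-Taubes \cite{ht} in dimension three. Zhou \cite{zhou} extended Mohnke's method using symplectic cohomology and dilations. For cosphere bundles, the closest earlier results are those of Guo-Zhou \cite{gz}, who treat $T^3$, $S^1 \times S^2$ and $S^3$, and of Bro\'ci\'c-Cant \cite{bc}, who treat manifolds that receive a submersion from a product of spheres. The latter class contains the flat manifolds, so the flat case of Theorem \ref{tori} is theirs. It contains no other nonpositively curved manifolds, and \cite{bc} lists negative curvature among the remaining problems. For general $Q$ the conjecture is known for special Legendrian isotopy classes, notably conormals, by Bro\'ci\'c-Cant-Shelukhin \cite{bcs}. See Ritter \cite{ritter} for fillable Legendrians, and Rabah \cite{rabah} and Hu-Shende-Wang \cite[Appendix B]{hsw} for criteria in terms of wrapped Fukaya categories. Our hypotheses concern only the homotopy class of the map $\Lambda \to Q$.

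The results above are special cases of a theorem in which only the base of a fibration carries a curvature condition. Let $\varpi: Q \to B$ be a fiber bundle of closed connected manifolds with connected fiber, where $B$ is nonpositively curved, and let $\Gamma = \pi_1(B)$. Suppose that the image of $\pi_1(\Lambda)$ in $\Gamma$ lies in a subgroup $P$. Every chord then has a {\em class} in the double coset space $P \backslash \Gamma / P$.

\begin{theorem} \label{main}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $B$ has rank one and $P$ is convex cocompact of infinite index;
\item[(b)] $B$ is not flat and $P$ is finitely generated and virtually abelian;
\item[(c)] $B$ is a circle and $P$ is trivial.
\end{enumerate}
Then for every contact form, either $\Lambda$ has a chord in the trivial class, or it has chords in infinitely many classes.
\end{theorem}

The idea of the proof is as follows. If there is no chord in the trivial class, then $\Lambda$ lifts to a Legendrian without chords in a non-compact cover. To this lift we attach two sheaves, one for the forward and one for the backward Reeb flow. Both are locally constant away from the front, and we show that neither has compact support. Two distant translates of the front can be separated by a hyperplane. The pairing of one sheaf with a translate of the other localizes to this hyperplane, where it is visibly non-zero. On the other hand, the pairing vanishes unless a chord joins the two translates.

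Two ingredients are borrowed. The device of doubling a Legendrian and sending one copy to infinity is due to Guillermou \cite{gui}, and the limit of a sheaf under a positive flow is a form of the wrapping of Kuo \cite{kuo}. Sheaves were used to count chords in one-jet bundles by Li \cite{li}. The new steps are Proposition \ref{noncompact}, Lemma \ref{twoends} and Proposition \ref{pairing}.

\section{Microlocal preliminaries}

In this section, we fix conventions and state the results from sheaf theory that are used later.

\subsection{Coefficients and singular supports}

The coefficient ring is the differential graded ring
\[ \kk = \F_2[u^{\pm 1}], \quad \deg(u) = 1, \]
with zero differential. Every $\kk$-module is a direct sum of copies of $\kk$, so a tensor product of non-zero modules is non-zero. A module is {\em finite} if the sum is finite. A {\em sheaf} is an object of the stable $\infty$-category of sheaves of $\kk$-modules, and all functors are derived. A {\em local system} is a locally constant sheaf, with no restriction on the rank. Since the characteristic is two, the dualizing sheaf of a manifold is a shift of $\kk$.

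For a sheaf $S$ on a manifold $M$, denote by $\ms(S) \subset T^*M$ its singular support and by $\ms^\infty(S) \subset S^*M$ the non-zero part. We identify subsets of $S^*M$ with cones in $T^*M$. Thus $S$ is a local system exactly where $\ms^\infty(S)$ is empty. Let
\[ \iota: T^*M \to T^*M, \quad S^* = \sHom(S,\kk) \]
denote the antipodal map and the dual sheaf. Let
\[ q: M \times \R \to M, \quad \pi: M \times \R \to \R \]
be the projections. Points of $T^*(M \times \R)$ are written $(y,T,\tau)$ with $y \in T^*M$. For an interval $I$ we write $\bH_I = \bH \otimes \kk_{M \times I}$.

We use the following facts from Kashiwara-Schapira \cite{ks}. See Kuo-Li \cite[Section 2]{kl} for the calculus of singular supports with general coefficients.

\begin{enumerate}
\item[(S1)] If $\ms^\infty(S) \cap \iota \ms^\infty(S') = \emptyset$, then $\ms(S \otimes S') \subset \ms(S) + \ms(S')$. If $S$ is constructible with finite stalks and $\ms^\infty(S) \cap \ms^\infty(S') = \emptyset$, then $\sHom(S,S') \cong S^* \otimes S'$ \cite[5.4.14]{ks}.

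\item[(S2)] If $\pi$ is proper on the support of $\bH$, then $(T,\tau) \in \ms(\pi_! \bH)$ only if $(y,T,\tau) \in \ms(\bH)$ for some $y$ in the zero section \cite[5.4.4]{ks}. For a covering map $\nu$, the set $\ms(\nu_! S)$ lies in the closure of the image of $\ms(S)$, since $\nu_! S$ is locally a direct sum over the sheets.

\item[(S3)] If $y \in \ms(q_! \bH)$, then there are points $(y_j,T_j,\tau_j) \in \ms(\bH)$ with $y_j \to y$ and $\tau_j \to 0$. This is Tamarkin's estimate \cite[Theorem 1.16]{gs}, which follows from \cite[6.3.1]{ks} by compactifying $\R$.

\item[(S4)] If $\ms(\bH) \subset \{ \tau \leq 0 \}$, then for every $b \in \R$ we have $q_!(\bH_{(-\infty,b]}) = 0$, and restriction to $\{ T < b \}$ does not change $q_* \bH$ \cite[Section 5.2]{ks}.

\item[(S5)] Suppose that $\ms^\infty(S)$ is contained in a connected smooth Legendrian $\Sigma$ in a neighborhood of $\Sigma$. Then the {\em microstalk} of $S$ is constant along $\Sigma$, and vanishes if and only if $\ms^\infty(S)$ misses $\Sigma$. Suppose that $\ms^\infty(S) \subset \Sigma$ everywhere. Then the sections of $S$ over the compact sublevel sets of a generic function change, at a regular value, only where the differential lies in $\Sigma$, and they change there by a shift of the microstalk \cite[5.4.17 and Section 7.5]{ks}.
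\end{enumerate}

We also record that if $\cA$ is a non-zero local system on a connected manifold $M$, then
\begin{equation} \label{detect}
\Gamma_c(M; \cA \otimes \cL) \neq 0 \quad \text{for some local system } \cL .
\end{equation}
Indeed, let the stalk of $\cL$ at $x$ be the chains on the space of paths from a base point $x_0$ to $x$. By Poincar\'e duality, the left-hand side is a shift of the stalk $\cA_{x_0}$.

\subsection{Flows and doubles}

A contact form inducing the standard co-orientation on $S^*M$ corresponds to a positive function $h$ on the complement of the zero section, homogeneous of degree one. Its Reeb flow is the Hamiltonian flow $\varphi_T$ of $h$. The flow of $h \circ \iota$ is $\iota \circ \varphi_{-T} \circ \iota$. Hence $\Lambda$ has no chord for $h$ if and only if $\iota \Lambda$ has no chord for $h \circ \iota$.

\begin{theorem} \label{gks}
{\rm (Guillermou-Kashiwara-Schapira \cite{gks}; see also \cite[Section 3]{kuo})}
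Let $\psi_T$, $T \in \R$, be the isotopy generated by a Hamiltonian $H_T$ that is homogeneous of degree one. For every sheaf $S$ on $M$ there is a sheaf $\mathbf{S}$ on $M \times \R$ that restricts to $S$ at $T = 0$ and satisfies
\[ \ms^\infty(\mathbf{S}) = \{ (y,T,-H_T(y)) \ | \ y \in \psi_T(\ms^\infty(S)) \} . \]
\end{theorem}

\begin{theorem} \label{double}
{\rm (Guillermou \cite[Parts 10 and 11]{gui}, Kuo-Li \cite[Section 4]{kl})}
Let $\Lambda \subset S^*M$ be a compact real analytic Legendrian and $\varphi_T$ a Reeb flow. For small $\epsilon > 0$ there is a sheaf $G$ with
\[ \ms^\infty(G) \subset \Lambda \cup \varphi_\epsilon(\Lambda) \]
whose microstalk along $\Lambda$ is $\kk$.
\end{theorem}

The doubling functor of \cite{kl} produces such a sheaf from any microsheaf of rank one on $\Lambda$. Our choice of $\kk$ guarantees that one exists. Indeed, over $\F_2$ the category of microsheaves on $\Lambda$ is the category of local systems twisted by the Maslov class, which acts by shifts. Over $\kk$ the shift is isomorphic to the identity.

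\section{Sheaves associated to Legendrians without chords}

In this section, we construct the sheaves used in the proof and study their behavior at infinity. Throughout the section, $\nu: X \to Q$ is a connected non-compact covering of a closed manifold. The function $h$ and its flow $\varphi_T$ are lifted from $Q$. We fix a compact connected real analytic Legendrian $\Lambda_0 \subset S^*X$ and assume that
\begin{equation} \label{nochord}
\varphi_T(\Lambda_0) \cap \Lambda_0 = \emptyset \quad \text{for all } T \neq 0 .
\end{equation}

\subsection{The construction}

\begin{lemma} \label{single}
There is a sheaf $E$ on $X$ with $\ms^\infty(E) = \Lambda_0$ and microstalk $\kk$.
\end{lemma}

\begin{proof}
We start with the sheaf $G$ of Theorem \ref{double} and push the second copy of $\Lambda_0$ to infinite time.

\step{Step 1: A family of sheaves.}
Choose a smooth function $\rho: \R \to [\epsilon,\infty)$ with $\rho = \epsilon$ for $T \leq 0$, $\rho' > 0$ for $T > 0$, and $\rho' = 1$ for $T \geq 1$. By \eqref{nochord}, the closed subsets
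\[ \Lambda_0 \times \R, \quad \{ (y,T) \ | \ y \in \varphi_{\rho(T)}(\Lambda_0) \} \]
of $S^*X \times \R$ are disjoint. Choose a cutoff function $\chi$, with support proper over $\R$, that equals zero near the first set and one near the second. Apply Theorem \ref{gks} to $G$ and the Hamiltonian $\rho' \chi h$. We obtain a sheaf $\bF$ on $X \times \R$ with $\ms^\infty(\bF) \subset \Sigma_0 \cup \Sigma_1$, where
\[ \Sigma_0 = \{ (y,T,0) \ | \ y \in \Lambda_0 \}, \quad
\Sigma_1 = \{ (y,T,-\rho'(T) h(y)) \ | \ y \in \varphi_{\rho(T)}(\Lambda_0) \} . \]
In particular $\tau \leq 0$ on $\ms(\bF)$, and $\bF \cong q^*G$ over $\{ T < 0 \}$. Define
\[ E = q_! \bF[1] . \]

\step{Step 2: The singular support of $E$ lies in $\Lambda_0$.}
By (S4) we have $q_! \bF \cong q_!(\bF_{(1,\infty)})$. The singular support of $\kk_{(1,\infty)}$ lies in $\{ \tau \leq 0 \}$. So by (S1), every point $(y,T,\tau)$ of $\ms(\bF_{(1,\infty)})$ with $y$ non-zero satisfies either $y \in \Lambda_0$ or $\tau \leq -h(y)$. The claim follows from (S3).

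\step{Step 3: The microstalk of $E$ is $\kk$.}
By (S4) we have $q_* \bF \cong G$. The counit $q^*G \to \bF$ is an isomorphism over $\{ T < 0 \}$. Its cone $\bC$ satisfies
\[ \ms^\infty(\bC) \subset \Sigma_0 \cup \Sigma_1 \cup \Sigma_2, \quad
\Sigma_2 = \{ (y,T,0) \ | \ y \in \varphi_\epsilon(\Lambda_0) \} . \]
The Legendrian $\Sigma_0$ is connected and disjoint from the closed set $\Sigma_1 \cup \Sigma_2$, and $\bC$ vanishes for $T < 0$. By (S5), $\ms^\infty(\bC)$ misses $\Sigma_0$. If $(y_j,T_j,\tau_j) \in \Sigma_1$, with $y_j$ converging to a non-zero covector and $\tau_j \to 0$, then $\rho(T_j) \to \epsilon$. Hence (S3) gives
\[ \ms^\infty(q_! \bC) \subset \varphi_\epsilon(\Lambda_0) . \]
The exact triangle $G \to E \to q_! \bC[1]$ now shows that $G$ and $E$ have the same microstalk along $\Lambda_0$.
\end{proof}

We normalize such a sheaf by removing its limit under the flow.

\begin{definition} \label{escape}
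Let $E$ be any sheaf as in Lemma \ref{single}, and let $\bE$ be the family given by Theorem \ref{gks} for the Hamiltonian $h$. By (S3), the sheaf $\cL_E = q_! \bE[1]$ is a local system. Using the unit of adjunction $\bE \to q^! q_! \bE = q^* \cL_E$, define
\[ \bA = \fib(\bE \to q^* \cL_E), \quad A = \bA|_{T = 0} = \fib(E \to \cL_E) . \]
We call $A$ a {\em forward sheaf} of $\Lambda_0$. A {\em backward sheaf} of $\Lambda_0$ is a forward sheaf of $\iota \Lambda_0$ for the Hamiltonian $h \circ \iota$.
\end{definition}

A forward sheaf has singular support $\Lambda_0$ at infinity and microstalk $\kk$. The counit $q_! q^! \to \mathrm{id}$ is an isomorphism, so
\begin{equation} \label{family}
q_! \bA = 0, \quad \ms^\infty(\bA) = \{ (y,T,-h(y)) \ | \ y \in \varphi_T(\Lambda_0) \} .
\end{equation}

\begin{example}
Let $X = F \times \R$ with a product metric, let $\varphi_T$ be the geodesic flow, and let $\Lambda_0$ be the lift of $\{ t = 0 \}$ co-oriented by $dt$. Then $A = \kk_{\{ t \geq 0 \}}$ is a forward sheaf and $A' = \kk_{\{ t \leq 0 \}}$ is a backward sheaf. If $g$ is the translation by $c > 0$, then
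\[ \Gamma_c(X; A \otimes g_* A') = \Gamma(F \times [0,c]; \kk) \neq 0 . \]
This reflects the family of chords from $\Lambda_0$ to $g \Lambda_0$.
\end{example}

\subsection{A vanishing property}

A forward sheaf pairs trivially with every sheaf that the forward flow avoids.

\begin{lemma} \label{vanish}
Let $A$ be a forward sheaf. Let $S$ be a sheaf on $X$ such that $\iota \ms^\infty(S)$ is disjoint from $\varphi_T(\Lambda_0)$ for all $T \geq 0$. Then
\[ \Gamma_c(X; A \otimes S) = 0 . \]
In particular, forward and backward sheaves pair trivially with all local systems.
\end{lemma}

\begin{proof}
Let $\bH = \bA \otimes q^*S$ and $\cG = \pi_! \bH$. Since $\tau < 0$ on $\ms^\infty(\bA)$, the estimate (S1) applies. It shows that $\tau \leq 0$ on $\ms(\bH)$, and that a point of $\ms(\bH)$ with $\tau \neq 0$ has the form
\[ (y_1 + y_2, T, -h(y_1)), \quad y_1 \in \varphi_T(\Lambda_0), \ y_2 \in \ms(S) . \]
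By hypothesis, $y_1 + y_2 \neq 0$ whenever $T \geq 0$.

We push forward first to $Q \times \R$ and then to $\R$. For $T$ in a bounded interval, the points with $\tau \neq 0$ lie over a compact subset of $X$. So locally only finitely many sheets of $\nu$ contribute such points, and the closure in (S2) adds no new ones. Since $Q$ is compact, (S2) shows that $\ms(\cG) \subset \{ \tau \leq 0 \}$ and that $\cG$ is locally constant near $[0,\infty)$.

By \eqref{family} and the projection formula,
\[ \Gamma_c(\R; \cG) = \Gamma_c(X; q_! \bA \otimes S) = 0 . \]
By (S4), $\Gamma_c((-\infty,0]; \cG) = 0$. Hence $\Gamma_c((0,\infty); \cG) = 0$, and so $\cG$ vanishes on $[0,\infty)$. Its stalk at $0$ is $\Gamma_c(X; A \otimes S)$.
\end{proof}

\subsection{Behavior at infinity}

Outside the front of $\Lambda_0$, which is compact, forward and backward sheaves are local systems. We show that these local systems cannot vanish on all the ends of $X$.

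\begin{lemma} \label{finite}
If a forward sheaf $A$ vanishes on a non-empty open set, then it is constructible with finite stalks.
\end{lemma}

\begin{proof}
Since $\Lambda_0$ is analytic, $A$ is locally constant along a subanalytic stratification \cite[8.4.2]{ks}. So the stalk at a point $x$ is $\Gamma(D;A)$ for a small closed ball $D$ around $x$. Choose a small ball $D_0$ near which $A$ vanishes, and an embedded closed ball $D_1$ containing $D$ and $D_0$ in its interior. We may grow either $D$ or $D_0$ to $D_1$ through the sublevel sets of a generic function without critical points in between. Since $\Lambda_0$ is compact, the differential meets it finitely many times. By (S5), both restriction maps
\[ \Gamma(D;A) \longleftarrow \Gamma(D_1;A) \longrightarrow \Gamma(D_0;A) = 0 \]
have finite cones.
\end{proof}

\begin{proposition} \label{noncompact}
Forward and backward sheaves do not have compact support.
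\end{proposition}

\begin{proof}
It suffices to treat a forward sheaf $A$. Suppose that it has compact support. Since $X$ is non-compact, Lemma \ref{finite} applies. By (S1) and compactness of the support,
\[ \cG := \pi_* \sHom(q^*A, \bA) \cong \pi_!(q^*A^* \otimes \bA) . \]
The second description and \eqref{family} give
\[ \Gamma_c(\R; \cG) = \Gamma_c(X; A^* \otimes q_! \bA) = 0 . \]
By (S1) and (S2), the sheaf $\cG$ is locally constant near every $T$ for which $\varphi_T(\Lambda_0)$ misses $\Lambda_0$. By \eqref{nochord}, it is locally constant on $\R - \{ 0 \}$. For such a sheaf, the sections supported at $0$ map isomorphically to the compactly supported sections. Thus $\Gamma_{\{ 0 \}}(\R; \cG) = 0$.

We compute the same module from the first description. The inclusion $i$ of $X \times \{ 0 \}$ is non-characteristic for $\bA$, so $i^! \bA \cong A[-1]$. By base change,
\[ \Gamma_{\{ 0 \}}(\R; \cG) = \Hom(A, i^! \bA) = \Hom(A,A)[-1] . \]
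Hence $A = 0$. This is impossible, since $A$ has microstalk $\kk$.
\end{proof}

For a cylinder we need the sharper statement that the two sheaves can be made to survive on opposite ends.

\begin{lemma} \label{twoends}
Suppose that $X \cong F' \times \R$ with $F'$ closed. Then there are a forward sheaf that is non-zero on one end of $X$ and a backward sheaf that is non-zero on the other end.
\end{lemma}

\begin{proof}
Let $A$ be a forward sheaf. If it is non-zero on both ends, then any backward sheaf will do, by Proposition \ref{noncompact}. Otherwise we may suppose that $A$ vanishes on the negative end. By Lemma \ref{finite} and Proposition \ref{noncompact}, it has finite stalks and agrees on the positive end with a non-zero local system $\cA$ pulled back from $F'$.

The dual $E' = A^*$ has $\ms^\infty(E') = \iota \Lambda_0$ and microstalk $\kk$. So it defines a backward sheaf
\[ A' = \fib(E' \to \cL_{E'}) . \]
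On the negative end $E'$ vanishes, and $A' \cong \cL_{E'}[-1]$ there. It remains to show that $\cL_{E'} \neq 0$.

We have $E' \otimes \cA \cong \sHom(A,\cA)$. Comparing compactly supported sections with all sections gives an exact triangle
\[ \Gamma_c(X; E' \otimes \cA) \to \Hom(A,\cA) \to \Hom(\cA|_{F'}, \cA|_{F'}) , \]
whose last term comes from the positive end. The last term contains the identity and so is non-zero. By Verdier duality, the middle term is a shift of the dual of $\Gamma_c(X; A \otimes \cA^*)$, which vanishes by Lemma \ref{vanish}. So the first term is non-zero. Applying Lemma \ref{vanish} to $A'$ gives
\[ \Gamma_c(X; \cL_{E'} \otimes \cA) \cong \Gamma_c(X; E' \otimes \cA) \neq 0 . \qedhere \]
\end{proof}

\section{Chords from separated translates}

In this section, we prove the results stated in the introduction. We work in the setting of Theorem \ref{main}. After an ambient contact isotopy, applied to both the Legendrian and the contact form, we may assume that $\Lambda$ is real analytic; see \cite[Chapter 6]{ce}.

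Let $H$ be the universal cover of $B$, let $n = \dim(H)$, and let $F$ be the fiber of $\varpi$. Denote by $\hat{Q} \cong F \times H$ the pull-back of $Q$ to $H$, on which $\Gamma$ acts by deck transformations. Let
\[ p: \hat{Q} \to X := \hat{Q}/P . \]
The Legendrian $\Lambda$ lifts to a compact Legendrian $\Lambda_0 \subset S^*X$. Denote its preimage by $\hat{\Lambda} \subset S^* \hat{Q}$. The full preimage of $\Lambda$ is the disjoint union of the translates $g \hat{\Lambda}$ for $g \in \Gamma/P$. A chord has class $PgP$ if it lifts to a trajectory from $\hat{\Lambda}$ to $g \hat{\Lambda}$. In particular, chords in the trivial class correspond to chords of $\Lambda_0$.

In each case of Theorem \ref{main}, $P$ acts cocompactly on a closed convex set $C \neq H$. In case (b) we take $C$ to be a flat, by the flat torus theorem \cite[II.7.2]{bh}, and in case (c) a point. Let $N$ be a closed metric neighborhood of $C$ that contains the image of $\hat{\Lambda}$ in $H$. Then $N$ is convex and $N/P$ is compact, while $X$ is not compact.

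Since $\Gamma$ acts properly, the family of translates $gN$, $g \in \Gamma/P$, is locally finite. Together with compactness of $N/P$, this has two consequences. The distance $d(N,gN)$ is attained, and for each $R$ only finitely many double cosets satisfy $d(N,gN) \leq R$.

\begin{definition}
Let $O, O'$ be components of $H - N$. An element $g \in \Gamma$ {\em joins} $O$ to $O'$ if
\[ gN \subset O, \quad N \subset gO' . \]
We say that we are in the {\em two-sided case} if $C$ is a flat of codimension one, as in case (b) or (c). Then $H - N$ has exactly two components $O_+$ and $O_-$.
\end{definition}

\subsection{The pairing}

Suppose that $\Lambda_0$ has no chord. Let $A$ and $A'$ be forward and backward sheaves of $\Lambda_0$, and let $\hat{A} = p^*A$ and $\hat{A}' = p^*A'$. Both are local systems over $H - N$.

\begin{proposition} \label{pairing}
Suppose that $\hat{A}$ is non-zero over $O$, that $\hat{A}'$ is non-zero over $O'$, and that $g$ joins $O$ to $O'$. Then $\Lambda$ has a chord of class $PgP$.
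\end{proposition}

\begin{proof}
Let $S = g_* \hat{A}'$. We compute the pairing of $\hat{A}$ with $S$.

\step{Step 1: A hyperplane separates $N$ from $gN$.}
Let $[x,x']$ be a shortest segment from $N$ to $gN$, with midpoint $o$. Let $z \in N$ be different from $x$. Since $N$ is convex, the triangle $oxz$ has angle at least $\pi/2$ at $x$. Since the curvature is nonpositive, its angle at $o$ is less than $\pi/2$. The same argument applies to $gN$ and $x'$.

Identify $H$ with $T_o H \cong \R^n$ by the exponential map, and let $t$ be the linear coordinate in the direction of $x'$. We have shown that
\[ N \subset \{ t < 0 \}, \quad gN \subset \{ t > 0 \} . \]
The half-space $\{ t \geq 0 \}$ is connected, misses $N$ and contains $gN$. So it lies in $O$. Similarly $\{ t \leq 0 \}$ lies in $gO'$. We now regard $t$ as a function on $\hat{Q} \cong F \times \R^n$. The half-spaces in $\R^n$ are contractible, so there are non-zero local systems $\cA, \cS$ on $\hat{Q}$ with
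\[ \hat{A} \cong \cA \ \text{on} \ \{ t \geq 0 \}, \quad S \cong \cS \ \text{on} \ \{ t \leq 0 \} . \]

\step{Step 2: The pairing localizes to the hyperplane.}
Let $\cL$ be any local system on $\hat{Q}$. Then $p_! \cL$ is a local system, so Lemma \ref{vanish} and the projection formula give
\begin{equation} \label{orth}
\Gamma_c(\hat{Q}; \hat{A} \otimes \cL) = 0 = \Gamma_c(\hat{Q}; S \otimes \cL) .
\end{equation}
Each closed half-space of $\hat{Q}$ is a product with the half-line $[0,\infty)$, so
\begin{equation} \label{half}
\Gamma_c(\{ t \geq 0 \}; \cL) = 0 = \Gamma_c(\{ t \leq 0 \}; \cL) .
\end{equation}
Consider the exact triangle
\[ \Gamma_c(\{ t < 0 \}; \hat{A} \otimes \cS \otimes \cL) \to
\Gamma_c(\hat{Q}; \hat{A} \otimes \cS \otimes \cL) \to
\Gamma_c(\{ t \geq 0 \}; \cA \otimes \cS \otimes \cL) . \]
The second term vanishes by \eqref{orth} and the third by \eqref{half}. Since $S \cong \cS$ on $\{ t < 0 \}$, it follows that
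\[ \Gamma_c(\{ t < 0 \}; \hat{A} \otimes S \otimes \cL) = 0 . \]
Exchanging the roles of $\hat{A}$ and $S$ gives the same vanishing on $\{ t > 0 \}$. Therefore
\[ \Gamma_c(\hat{Q}; \hat{A} \otimes S \otimes \cL) \cong
\Gamma_c(\{ t = 0 \}; \cA \otimes \cS \otimes \cL) . \]
The hypersurface $\{ t = 0 \} \cong F \times \R^{n-1}$ is connected and is a deformation retract of $\hat{Q}$. Since $\cA \otimes \cS \neq 0$, by \eqref{detect} we may choose $\cL$ so that the right-hand side is non-zero.

\step{Step 3: A non-zero pairing forces a chord.}
For this choice of $\cL$,
\[ \Gamma_c(X; A \otimes p_!(S \otimes \cL)) \neq 0 . \]
The set $p(g \hat{\Lambda})$ is a union of components of the preimage of $\Lambda$ in $S^*X$, and so is closed. By (S2) it contains $\iota \ms^\infty(p_!(S \otimes \cL))$. By Lemma \ref{vanish}, it meets $\varphi_T(\Lambda_0)$ for some $T \geq 0$. Lifting gives a trajectory from $\hat{\Lambda}$ to $g \hat{\Lambda}$. These sets lie over the disjoint sets $N$ and $gN$, so $T > 0$.
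\end{proof}

\subsection{Existence of separated translates}

\begin{lemma} \label{translates}
Let $R > 0$. In the two-sided case, let $(O,O')$ be $(O_+,O_-)$ or $(O_-,O_+)$. Otherwise, let $O, O'$ be any components of $H - N$. Then some $g \in \Gamma$ with $d(N,gN) > R$ joins $O$ to $O'$.
\end{lemma}

\begin{proof}
In case (c), take a large translation of the appropriate sign.

\step{Step 1: Case (a).}
Let $N_R$ be the closed $R$-neighborhood of $N$. Choose a geodesic ray in $O$ that leaves $N$ normally. Its distance from $N$ is unbounded. So its endpoint in $\partial H$ is not in the closure of the convex set $N_R$ in $H \cup \partial H$. Choose a neighborhood $U$ of this endpoint that misses $N_R$ and for which $U \cap H$ is connected. Then $U \cap H \subset O$. Choose $U'$ in the same way for $O'$.

By Ballmann \cite[III.3.3 and III.3.4]{ballmann}, there is $\gamma \in \Gamma$ that acts on $H \cup \partial H$ with north-south dynamics, with attracting point in $U$ and repelling point in $U'$. The closure of $N$ contains neither point. So for large $j$ we have $\gamma^j N \subset U$ and $\gamma^{-j} N \subset U'$. Take $g = \gamma^j$.

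\step{Step 2: In case (b), each double coset has polynomial growth.}
Fix $o \in C$ and $g \in \Gamma$, and write $|\gamma| = d(o,\gamma o)$. The function $f(x) = d(x,gC)$ on $C$ is convex and invariant under
\[ P_g = P \cap gPg^{-1} . \]
Its sublevel sets are compact modulo $P_g$. Indeed, suppose that $a \in P$ and $f(ao)$ is bounded. Then $a^{-1}gC$ meets a fixed ball. This leaves finitely many possibilities for the coset $a^{-1}gP$, and hence for the coset $P_g a$.

So there is $c > 0$ such that $f > f(o) + 1$ at all points of $C$ whose distance from the orbit $P_g o$ is at least $c$. Convexity along a shortest segment from $P_g o$ to $x$ gives
\[ d(x, P_g o) \leq c(f(x) + 1), \quad x \in C . \]
Now let $\gamma = a g b$ with $a,b \in P$ and $|\gamma| \leq L$. Then $f(a^{-1}o) \leq L$. So there is $s \in P_g$ with $|as| \leq c(L+1)$. We may write
\[ \gamma = (as) \, g \, b', \quad b' = g^{-1} s^{-1} g b \in P , \]
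where $|b'| \leq L + c(L+1) + |g|$. The group $P$ acts properly on the flat $C$. Hence the number of such $\gamma$ is $O(L^{2 \dim C})$.

\step{Step 3: In case (b), each component $O$ contains a distant translate.}
The elements $\gamma$ with $d(N,\gamma N) \leq R$ form finitely many double cosets. By Step 2, the number of them with $|\gamma| \leq L$ grows polynomially in $L$. Following a normal ray from $o$, we see that $O$ contains a ball of radius $L$ whose center has distance $L + O(1)$ from $o$. Since $B$ is not flat, $\Gamma$ has exponential growth, by Avez \cite{avez}. So for large $L$ this ball contains a point $\gamma o$ with $d(N,\gamma N) > R$. Then $\gamma N \subset O$.

If $C$ has codimension at least two, then $H - N$ is connected and the proof is complete.

\step{Step 4: Case (b) with $C$ of codimension one.}
An element joins $O_+$ to $O_-$ exactly when its inverse joins $O_-$ to $O_+$. So it suffices to treat one of these two pairs. By Step 3, choose $g_\pm$ with $g_\pm N \subset O_\pm$ and $d(N,g_\pm N) > R$. We are done unless $N \subset g_+ O_+$ and $N \subset g_- O_-$. In that case let $g = g_+ g_-$.

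The connected set $g_+(N \cup O_-)$ misses $N$ and contains $g_+ N$, so it lies in $O_+$. Hence
\[ gN \subset g_+ O_- \subset O_+ . \]
The connected set $N \cup O_+$ misses $g_- N$ and contains $N$, so it lies in $g_- O_-$. Hence
\[ N \subset g_+ O_+ \subset g O_- . \]
Finally, every path from $N$ to $gN$ crosses $g_+ N$, so $d(N,gN) > R$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that there is no chord in the trivial class, so that \eqref{nochord} holds. Choose forward and backward sheaves of $\Lambda_0$. The part of $X$ over $N/P$ is compact. By Proposition \ref{noncompact}, there are components $O, O'$ of $H - N$ over which $\hat{A}$ and $\hat{A}'$, respectively, are non-zero.

In the two-sided case we may arrange that $O \neq O'$. Indeed, if some element of $P$ exchanges $O_+$ and $O_-$, then both sheaves are non-zero over both components. Otherwise the normal exponential map of $C$ identifies $H/P$ with $(C/P) \times \R$. Then $X \cong F' \times \R$ with $F'$ closed, and we choose the sheaves as in Lemma \ref{twoends}.

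By Lemma \ref{translates}, there are elements $g$ joining $O$ to $O'$ with $d(N,gN)$ arbitrarily large. They represent infinitely many double cosets. By Proposition \ref{pairing}, each of these is the class of a chord.
\end{proof}

We use below that chords in the cosphere bundle of a finite cover of $Q$ project to chords in $S^*Q$.

\begin{proof}[Proof of Theorems \ref{tori} and \ref{rankone}]
Theorem \ref{rankone} is case (a) of Theorem \ref{main} with $B = Q$. For Theorem \ref{tori}, the finitely generated amenable group $P_\Lambda$ is virtually abelian, by Adams-Ballmann \cite{ab}. If $Q$ is not flat, apply case (b) with $B = Q$.

If $Q$ is flat, pass to a finite cover that is a torus and to a component of the preimage of $\Lambda$. The image of its fundamental group has infinite index in the lattice, and so is killed by a surjection to $\Z$. This surjection is induced by a fibration over the circle with connected fibers, and case (c) applies.

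Finally, suppose that $\Lambda$ is a torus. Then $P_\Lambda$ is abelian of rank less than $\dim(Q)$. It has infinite index, because the finite covers of $Q$ are closed aspherical manifolds of dimension $\dim(Q)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hyp}]
For the first item, we use the tameness theorem of Agol and Calegari-Gabai \cite{agol,cg} together with Canary's covering theorem \cite{canary}. A finitely generated subgroup of infinite index in $\pi_1(Q)$ is either convex cocompact, or commensurable with the fiber group of a finite cover that fibers over the circle. Apply Theorem \ref{rankone} in the first case. In the second, apply case (c) of Theorem \ref{main} in the finite cover. A subgroup of finite index has first Betti number at least $b_1(Q)$, which gives the last sentence of the item.

For the second item, the universal cover of $Q$ is $\delta$-hyperbolic for a universal constant $\delta$. By Kapovich-Weidmann \cite{kw}, there is a constant $r(m)$ with the following property: if no non-trivial element moves a point by less than $r(m)$, then every subgroup with $m$ generators is free and quasi-isometrically embedded. Such a subgroup is convex cocompact \cite{bowditch}. It has infinite index, since the fundamental group of a closed aspherical manifold of dimension at least two is not virtually free. Theorem \ref{rankone} applies.
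\end{proof}

\end{document}
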